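# Hölder stability for the hyperbolic Dirichlet-to-Neumann map on all non-trapping manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every compact non-trapping Riemannian manifold with boundary, the Dirichlet-to-Neumann map of the wave equation determines the metric and a potential with Hölder stability, for every exponent less than 1. We assume neither genericity, nor convexity, nor absence of conjugate points. The data may be measured in an arbitrarily weak Sobolev operator norm. The proof does not use the geodesic X-ray transform.

## 1. Results

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$ with nonempty boundary. A *pair* $c=(g,q)$ consists of a smooth Riemannian metric and a smooth real function. Put $P_c=-\Delta_g+q$. For $\phi\in C_c^\infty((0,T)\times\partial M)$, solve
$$(\partial_t^2+P_c)u=0,\qquad u|_{(0,T)\times\partial M}=\phi,\qquad u=0\text{ near }t=0,$$
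and set $\Lambda_c\phi=\partial_\nu u\,dS_g$. Then $\Lambda_{\psi^*c}=\Lambda_c$ for $\psi\in\mathrm{Diff}_\partial$, the group of smooth diffeomorphisms fixing $\partial M$ pointwise. We measure the data in the $H^s\to H^{-s}$ norm
$$\delta_s(c_1,c_2)=\sup\Big|\int_0^T\!\!\int_{\partial M}\phi'\,(\Lambda_{c_1}-\Lambda_{c_2})\phi\;dt\Big|,$$
where $\phi,\phi'\in C_c^\infty((0,T)\times\partial M)$ have $H^s$ norm at most 1.

Let $L(g)$ be the supremum of the lengths of geodesic segments in $M$. Here a geodesic is a solution of the geodesic equation, and it may touch $\partial M$. The metric is *non-trapping* if $L(g)<\infty$. For a simple metric, $L(g)$ is the diameter.

**Theorem 1.** Let $c_0=(g_0,q_0)$ be a pair with $L(g_0)<T$. Let $m,s\ge1$ be integers and $0<\mu<1$. There are $K,\varepsilon_0,C>0$ such that, for any two pairs with $\|c_i-c_0\|_{C^K}<\varepsilon_0$, some $\psi\in\mathrm{Diff}_\partial$ satisfies
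$$\|\psi^*g_2-g_1\|_{C^m(M)}+\|\psi^*q_2-q_1\|_{C^m(M)}\le C\,\delta_s(c_1,c_2)^\mu .\tag{1}$$
If $g_1=g_2$, one can take $\psi=\mathrm{id}$.

**Theorem 2.** Let $\mathcal K$ be a $C^\infty$-compact set of pairs, each with $L(g)<T$. For $m,s,\mu$ as above there is $C$ such that any $c_1,c_2\in\mathcal K$ satisfy (1) for some $\psi\in\mathrm{Diff}_\partial$.

The threshold $L(g)$ cannot be lowered in general. In the Euclidean unit ball, changes near the centre are invisible when $T<2$.

### Previous results

Uniqueness holds on every manifold, by the boundary control method of Belishev and Kurylev [BK, KKL] and Tataru's unique continuation theorem [T]. The best general stability estimate I know of is of log-log type [BILL]. Stronger estimates were known in the following cases.

- Stefanov and Uhlmann [SU1] proved Hölder stability near simple metrics whose X-ray transform on 2-tensors is s-injective, which is a generic condition. Montalto [Mo] added lower order terms.
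- Bellassoued and Dos Santos Ferreira [BD] treated potentials and conformal factors on simple manifolds.
- Bao and Zhang [BZ] treated conformal factors under conditions on the caustics. Stefanov, Uhlmann and Vasy [SUV] did so under a convex foliation condition.
- Arnaiz and Guillarmou [AG] treated potentials and conformal factors for hyperbolic trapping without conjugate points. They point out that stability for non-simple metrics is an open question.
- Liu and Oksanen [LO] used exact controllability to recover the low frequencies of a sound speed stably.

All of these except [LO] pass through X-ray tomography, boundary rigidity or lens rigidity. That route meets serious obstacles. Boundary rigidity of simple manifolds is open for $n\ge3$, simple manifolds need not have convex foliations [La], and conjugate points cause cancellations in the X-ray transform [MSU].

To my knowledge, Theorems 1 and 2 are new already for general simple metrics when $n\ge3$. They are also new for potentials on a fixed general non-trapping manifold. They do not cover trapping or $\mu=1$. The coefficients are smooth, and the constants, including $K$, are not explicit and depend on $c_0$ or $\mathcal K$.

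**Comparison of norms.** The paper [SU1] uses the $H^1\to L^2$ distance $\delta_*$ between the maps $\phi\mapsto\partial_\nu u$. The local argument of [SU1, §3] bounds the $L^2$ difference of the boundary metrics by $C\delta_*$. Hence $\delta_s\le C\delta_*$ for $s>n/2$, and (1) holds with $\delta_*$ too. The weak norm matters: for metrics that agree near $\partial M$, smallness of $\delta_*$ forces lens data to coincide exactly [BZ, SUV].

The method also applies to the linearized Calderón problem.

**Corollary 3.** Let $(M,g)$ be non-trapping and let $\Omega\subset\mathbb R\times M$ be a compact smooth domain with the product metric. Products of two smooth harmonic functions on $\Omega$ span a dense subspace of $L^1(\Omega)$.

Earlier density results on such manifolds assume injectivity of the X-ray transform [DKLS] or analyticity [KLS, BLU].

### The two main ideas

First, we prove that the linearized problem is injective modulo gauge, even on distributions. An element of its kernel gives a skew-symmetric operator that preserves domains of influence. This operator must be local, and then must have order at most one. This is a linearized boundary control argument; see [OYY] for an earlier linearization of that method.

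Second, we prove a linear estimate by testing with two crossing Gaussian beams, an idea used in [DKLLS]. The known difficulty is that the beams may meet more than once (compare [St]). We make them collide almost head-on. Non-trapping then forces every other meeting to probe a *strictly lower frequency*. In a norm of very negative order, those meetings are a small error.

## 2. The linearized map

Let $X$ be the double of $M$, and put $O=X\setminus M$. This is a connected open set with smooth boundary. Extend $c_0$ smoothly to $X$ so that, in some coordinate ball in $O$,
$$g_0=e^{2\Phi}dx^2,\qquad \Phi=\sum_{l=1}^n l\,x_l^4 .$$
The scalar curvature there is $-24(n-1)\sum l\,x_l^2+O(|x|^6)$. A Killing field $Y$ preserves this function. So $Y(0)=0$, and the skew matrix $\nabla Y(0)$ commutes with a diagonal matrix with distinct entries, hence vanishes. Thus $(O,g_0)$ has no nonzero Killing field.

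Translate the measurement interval to $(-T/2,T/2)$. Fix $\tau$ with $L(g_0)/2<\tau<T/2$, and put $I=(-\tau,\tau)$. Then
$$\text{every unit speed }g_0\text{-geodesic }I\to X\text{ meets }O.\tag{2}$$

All pairings are complex bilinear. Let $c$ be a pair on $X$ and let $f,f'\in C_c^\infty(I\times O)$. Define $u=u^f$ and $v=v^{f'}$ on $\mathbb R\times X$ by
$$(\partial_t^2+P_c)u=f,\quad u|_{t<-\tau}=0;\qquad(\partial_t^2+P_c)v=f',\quad v|_{t>\tau}=0 .$$
Set
$$\Theta=\langle du,dv\rangle_g-u_tv_t+quv,\qquad J_c(u,v)=\int_I\!\int_X\Theta\,dV_g\,dt,$$
$$E(u,v)=\big(\tfrac12\Theta\,g-du\odot dv,\ uv\big),$$
where $\odot$ is the symmetrized tensor product.

A *perturbation* $\mathbf h=(h,\rho)$ consists of a symmetric 2-tensor and a function, both possibly distributions. Define
$$\mathcal A_c\mathbf h(f,f')=\Big\langle\mathbf h,\int_IE(u,v)\,dt\Big\rangle,\qquad \|\mathcal A_c\mathbf h\|_s=\sup_{\|f\|_{H^s},\|f'\|_{H^s}\le1}|\mathcal A_c\mathbf h(f,f')| .$$
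This is the derivative of $J_c(u,v)$ in the direction $\mathbf h$, with $u,v$ held fixed.

For a vector field $Y$, put $D_cY=(\mathcal L_Yg,Yq)$. Differentiating $J_{\psi^*c}(\psi^*u,\psi^*v)=J_c(u,v)$ along the flow of $Y$ gives
$$\mathcal A_c(D_cY)(f,f')=-\Big\langle Y,\int_I(f\,dv+f'du)\,dt\Big\rangle .\tag{3}$$
By density this holds for distributional $Y$. In particular, $\mathcal A_cD_cY=0$ if $Y|_O=0$.

**A Korn inequality.** Let $H^l(O)$ denote the space of restrictions of elements of $H^l(X)$. For every integer $r\ge0$, and for $g$ in a $C^\infty$ neighbourhood of $g_0$ depending on $r$,
$$\|Y\|_{H^{1-r}(O)}\le C_r\|\mathcal L_Yg\|_{H^{-r}(O)},\qquad Y\in H^{1-r}(O).\tag{4}$$
To see this, use Nečas's inequality $\|z\|_{H^l}\le C(\|\nabla z\|_{H^{l-1}}+\|z\|_{H^{l-1}})$, valid on $O$ for all integers $l$ [N, AmG]. The tensor $\nabla^2Y$ is a linear combination of components of $\nabla\mathcal L_Yg_0$ and curvature times $Y$. Applying the inequality twice therefore gives (4) for $g_0$, with an extra term $C\|Y\|_{H^{-r}(O)}$. Compactness and the absence of Killing fields remove this term. The resulting estimate is stable under small changes of $g$.

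**The solenoidal part.** For $g$ near $g_0$, the operator $Y\mapsto\operatorname{div}_g\mathcal L_Yg$ on $X$ is elliptic, self-adjoint and injective, hence invertible. So every $\mathbf h\in L^2(X)$ has a unique decomposition
$$\mathbf h=\mathbf k+D_cY,\qquad\mathbf k=(k,\varrho),\qquad\operatorname{div}_gk=0.\tag{5}$$
Uniformly for $c$ near $c_0$,
$$\|Y\|_{H^1}\le C\|h\|_{L^2},\qquad\|\mathbf k\|_{H^{1/4}}\le C\|\mathbf h\|_{H^{1/4}}.\tag{6}$$

## 3. Injectivity of the linearized map

In this section $c=c_0$, and we drop the subscript.

**Theorem 4.** Let $\mathbf h$ be a distributional perturbation supported in $M$. If $\mathcal A\mathbf h=0$, then $\mathbf h=DZ$ for a distributional vector field $Z$ supported in $M$.

We use two classical results.

**Unique continuation** [T, KKL]. If a solution of $(\partial_t^2+P)z=0$ vanishes on $(-t_0,t_0)\times U$, with $U$ open, then it vanishes where $|t|+d(x,U)<t_0$. This applies to distributions, since mollifying in $t$ produces smooth solutions.

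For $\phi\in\mathcal D'(X)$, let $z_\phi$ be the solution with Cauchy data $(0,\phi)$ at $t=0$. It is odd in $t$, and
$$\langle u^f(0),\phi\rangle=-\int_{t<0}\langle f,z_\phi\rangle\,dt.\tag{7}$$

**Exact controllability** [RT, BLR]. By (2) and compactness, there is a real $\eta\in C_c^\infty(O)$ such that every unit speed geodesic $I\to X$ meets $\{\eta\ne0\}$. This geometric control condition gives, for every $m$,
$$\|\phi\|_{H^{-m}}\le C_m\|\eta z_\phi\|_{L^2(I;H^{1-m})}.$$
The standard proof works at every Sobolev index: Egorov's theorem and Gårding's inequality give the estimate up to a compact term, which unique continuation removes. By (7), oddness and duality, the map
$$L^2((-\tau,0);H^{m-1}(X))\to H^m(X),\qquad f_0\mapsto u^{\eta f_0}(0),\tag{8}$$
is onto. It therefore has a bounded right inverse.

**Proof of Theorem 4.**

*Step 1: the linearized wave.* Near $M$ we have $(\partial_t^2-\Delta)(uv)=-2\Theta$, so $\int\Theta\,dt=\frac12\Delta\int uv\,dt$. Therefore
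$$\mathcal A\mathbf h(f,f')=\int_I\langle Bu,v\rangle\,dt,\qquad Bu=\operatorname{div}(h\nabla u)+\big(\tfrac14\Delta\operatorname{tr}h+\rho\big)u .$$
The operator $B$ is symmetric and does not enlarge supports. Fix $m$ so large that $B:H^m\to H^{-m-1}$ is bounded. Let $w^f$ solve
$$(\partial_t^2+P)w^f=-Bu^f,\qquad w^f|_{t<-\tau}=0.$$
Then $\int\langle w^f,f'\rangle\,dt=-\mathcal A\mathbf h(f,f')=0$ for all $f'$. So $w^f=0$ on $I\times O$.

*Step 2: a skew operator.* Let $\mathcal F=C_c^\infty((-\tau,0)\times O)$. Following Blagoveshchenskii's argument (see [KKL]), for $f,f'\in\mathcal F$ put
$$S(t,t')=\langle w^f(t),u^{f'}(t')\rangle+\langle u^f(t),w^{f'}(t')\rangle .$$
Since $P$ and $B$ are symmetric, on $I\times I$ we have
$$(\partial_t^2-\partial_{t'}^2)S=\langle f(t),w^{f'}(t')\rangle-\langle w^f(t),f'(t')\rangle=0 .$$
Also $S=0$ for $t$ near $-\tau$. Hence $S(0,0)=0$, that is,
$$\langle w^f(0),u^{f'}(0)\rangle=-\langle u^f(0),w^{f'}(0)\rangle.\tag{9}$$

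Energy estimates give $\|w^{\eta f_0}(0)\|_{H^{-m}}\le C\|f_0\|_{L^2H^{m-1}}$. So (9) extends by density to $f'=\eta f_0$ with $f_0$ as in (8). Using the right inverse of (8), we get
$$\|w^f(0)\|_{H^{-m}}\le C\|u^f(0)\|_{H^m},\qquad f\in\mathcal F .$$
By (8), the states $u^f(0)$ with $f\in\mathcal F$ are dense in every Sobolev space. Thus $Vu^f(0)=w^f(0)$ defines a bounded operator $V:H^m\to H^{-m}$. By (9) it is skew-symmetric.

Replacing $f$ by $f_{tt}$ replaces $u^f(0)$ by $-Pu^f(0)$, and $w^f(0)$ by $-Pw^f(0)-Bu^f(0)$. By density,
$$B=VP-PV\quad\text{on }C^\infty(X).\tag{10}$$

*Step 3: $V$ is local.* Let $p\in O$ and $0<R<\tau$, and write $\mathsf B(p,R)$ for the open metric ball. Choose $\epsilon<R$ with $\mathsf B(p,\epsilon)\subset O$. Consider sources
$$f\in C_c^\infty\big((\epsilon-R,0)\times\mathsf B(p,\epsilon)\big).$$
By finite speed of propagation, $u^f(t)$ and $Bu^f(t)$ are supported in $\overline{\mathsf B}(p,R+t)$. Hence $w^f(0)$ is supported in $\overline{\mathsf B}(p,R)$.

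If $\phi\in H^{-m}$ annihilates all these states $u^f(0)$, then (7), oddness and unique continuation give $\phi=0$ on $\mathsf B(p,R)$. By Hahn–Banach, the $H^m$ closure of these states contains $C_c^\infty(\mathsf B(p,R))$. Consequently
$$\operatorname{supp}V\phi\subset\overline{\mathsf B}(p,R)\quad\text{for }\phi\in C_c^\infty(\mathsf B(p,R)).\tag{11}$$
If $\overline{\mathsf B}(p,R)\subset O$, then $Bu^f(t)=0$ for $t\le0$, so $V\phi=0$. Thus $V$ annihilates $C_c^\infty(O)$.

By (11) and skew-symmetry, the Schwartz kernel of $V$ vanishes near $(x,y)$ whenever some $p\in O$ satisfies
$$d(p,x)<\tau,\qquad d(p,x)\ne d(p,y).$$
Such a $p$ exists whenever $x\ne y$. Indeed, by (2) choose $p_0\in O\setminus\{x\}$ with $d(p_0,x)<\tau$. Let $p_1\in O$ lie slightly further along a minimizing geodesic from $p_0$ to $x$. Suppose both points are equidistant from $x$ and $y$. Then the segment from $p_0$ to $p_1$, followed by a minimizing segment to $y$, is minimizing. It has no corner, so $y=x$.

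The kernel of $V$ is therefore supported on the diagonal. So $V$ is a differential operator of finite order with distributional coefficients [H, Theorem 5.2.3]. Its coefficients vanish on $O$.

*Step 4: $V$ has order at most one.* Suppose its order is $d\ge2$. Since $B$ has order at most 2, the terms of order $d+1$ in (10) vanish. This says that the principal symbol of $V$ Poisson commutes with $|\xi|_g^2$. That symbol is thus a distribution invariant under the geodesic flow. It vanishes over $O$, so it vanishes everywhere by (2), a contradiction.

By skew-symmetry, $V=Z+\frac12\operatorname{div}Z$ for a vector field $Z$ supported in $M$. The second order terms in (10) give $h=\mathcal L_Zg$, so $\operatorname{tr}h=2\operatorname{div}Z$. Applying (10) to the constant function 1 gives
$$\tfrac12\Delta\operatorname{div}Z+\rho=Zq+\tfrac12\Delta\operatorname{div}Z .$$
Hence $\rho=Zq$. ∎

## 4. Three tools

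### 4.1. Almost head-on collisions

The following lemma concerns the metric $g_0$. Two parametrized geodesics *meet* at time $t$ if $\gamma_1(t)=\gamma_2(t)$. Meeting times of distinct unit speed geodesics are separated by at least the injectivity radius of $X$.

**Lemma 5.** There are $\epsilon,\kappa\in(0,1)$ with the following property. Let $e\in T_xX$ be a unit vector. After replacing $e$ by $-e$ if necessary, there is $\ell\in(0,\tau-\epsilon)$ such that the following holds. If $\gamma_1,\gamma_2$ are geodesics with $\gamma_i(0)=x$ and unit initial velocities $\omega_i$ satisfying $|\omega_1-e|+|\omega_2+e|\le\epsilon$, then:

(a) $\gamma_1(-t)\in O$ and $\gamma_2(t)\in O$ for $\ell\le t\le\ell+\epsilon$;

(b) they do not meet for $\ell\le|t|\le\ell+\epsilon$;

(c) at each meeting time with $0<|t|\le\ell$,
$$|\dot\gamma_1(t)-\dot\gamma_2(t)|\le\kappa\,|\omega_1-\omega_2| .$$

**Proof.** Let $\gamma$ be the geodesic with initial velocity $e$, and put $\ell_0=\inf\{|t|:\gamma(t)\in O\}<\tau$. Let $\Pi\in(0,\infty]$ be the least period of $\gamma$. Then $\Pi/2>\ell_0$, since otherwise $M$ would contain a closed geodesic.

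The geodesics $\gamma(t)$ and $\gamma(-t)$ meet at a discrete set of times, and $O$ is open. So, after possibly reversing $e$, we can choose $0<\ell<\min(\tau,\Pi/2)$ with
$$\gamma(-\ell)\in O,\qquad\gamma(\ell)\ne\gamma(-\ell).$$

At a meeting time of $\gamma(t)$ and $\gamma(-t)$, their relative speed is $|\dot\gamma(t)+\dot\gamma(-t)|$. For $t\neq0$, this equals 2 only if $2|t|$ is a period. It is therefore less than 2 when $0<|t|\le\ell$.

Meeting times are closed under limits of geodesics, and nonzero meeting times stay away from 0. Hence (a)–(c) hold, with this $\ell$ and some $\epsilon,\kappa\in(0,1)$, for all unit vectors in a neighbourhood of $(x,e)$. Finitely many such neighbourhoods and their reversals cover the unit sphere bundle. Take the least $\epsilon$ and the largest $\kappa$. ∎

### 4.2. A wave packet norm

Fix finitely many charts $U_\alpha$ covering $X$, each relatively compact in a larger chart. Fix a partition of unity $\chi_\alpha\in C_c^\infty(U_\alpha)$, and $\tilde\chi_\alpha\in C_c^\infty(U_\alpha)$ equal to 1 near $\operatorname{supp}\chi_\alpha$. In each chart, extend $g_0$ to a metric on $\mathbb R^n$ that is Euclidean outside a compact set, and put
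$$W(x,\xi)=1+|\xi|_{g_0(x)}.$$
Norms of coordinate covectors without a subscript are Euclidean, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

The *packet* with profile $a\in\mathcal S(\mathbb R^n)$, centre $(x,\xi)$ and scale $\lambda$ is
$$[a]_{x,\xi,\lambda}(y)=\lambda^{n/2}e^{i\xi\cdot(y-x)}a\big(\sqrt\lambda\,(y-x)\big).$$
Fix a real $b\in\mathcal S$ with $\hat b=1$ on the unit ball. For a distributional function or tensor $k$ and an integer $N\geq1$, define
$$|k|_N=\sup_{\alpha,x,\xi}\,W(x,\xi)^{-N}\,\big|(\chi_\alpha k)\big([b]_{x,\xi,\langle\xi\rangle}\big)\big| .$$
Here components act on test functions using Lebesgue measure, and we take the largest component. This quantity is finite if $k\in L^2$ and $N\ge n/4$.

The essential point of the next lemma is that $p$ does not depend on $N$.

**Lemma 6.** (a) $\|k\|_{H^{-N-n-1}(X)}\le C_N|k|_N$.

(b) Given $A>1$, there are continuous seminorms $p$ and $p_N$ on $\mathcal S$, with $p$ independent of $N$, such that for large $\lambda$ and $\lambda/A\le|\xi|\le A\lambda$,
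$$\big|(\tilde\chi_\alpha k)([a]_{x,\xi,\lambda})\big|\le|k|_N\,W(x,\xi)^N\big(p(a)+\lambda^{-1/2}p_N(a)\big).$$

**Proof.** Suppose $\phi\in\mathcal S$ has Fourier support in the ball with centre $\xi$ and radius $\langle\xi\rangle^{1/2}$. Then $\phi=\int\phi(x)[b]_{x,\xi,\langle\xi\rangle}\,dx$, so
$$|(\chi_\alpha k)(\phi)|\le|k|_N\int W(x,\xi)^N|\phi(x)|\,dx.\tag{12}$$

Take a smooth partition of unity in frequency consisting of lattice translates of one function, supported in balls of radius $(2A)^{-1/2}$ about the lattice points $\nu$. Write $\phi=\sum\phi_\nu$ for the corresponding decomposition of an arbitrary $\phi\in\mathcal S$. Since $\|\phi_\nu\|_{L^1}\le C_r\langle\nu\rangle^{-r}\|\phi\|_{W^{r,1}}$, (12) gives
$$|(\chi_\alpha k)(\phi)|\le C_N|k|_N\|\phi\|_{W^{N+n+1,1}}.\tag{13}$$
This proves (a).

We first prove (b) with $\chi_\alpha$ in place of $\tilde\chi_\alpha$. Decompose the profile as $a=\sum a_\nu$. The sum over $|\nu|>\lambda^{1/4}$ is $O(\lambda^{-\infty})$ in $\mathcal S$, with bounds given by seminorms of $a$. Its contribution is controlled by (13).

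For $|\nu|\le\lambda^{1/4}$ we have $|\xi+\sqrt\lambda\,\nu|\ge\lambda/(2A)$. So (12) applies to $[a_\nu]_{x,\xi,\lambda}$ with frequency $\xi+\sqrt\lambda\,\nu$. Moreover,
$$\frac{W(x+z/\sqrt\lambda,\ \xi+\sqrt\lambda\,\nu)^N}{W(x,\xi)^N}\le\Big(1+C\frac{|z|+|\nu|}{\sqrt\lambda}\Big)^N\le1+\frac{C_N}{\sqrt\lambda}(1+|z|+|\nu|)^N .$$
Summing over $\nu$ gives the estimate with $p(a)=\sum_\nu\|a_\nu\|_{L^1}$.

Finally, write $\tilde\chi_\alpha k=\sum_\beta\tilde\chi_\alpha\tilde\chi_\beta\chi_\beta k$. If $x$ is at a fixed positive distance from $\operatorname{supp}(\tilde\chi_\alpha\tilde\chi_\beta)$, the corresponding term is negligible by (13). Otherwise $x$ lies in a fixed compact subset of $U_\alpha\cap U_\beta$. In the chart $U_\beta$, the function $\tilde\chi_\alpha\tilde\chi_\beta[a]_{x,\xi,\lambda}$ is then a packet of the same scale, centred at the same point of $T^*X$. In particular $W$ is unchanged.

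The new profile is obtained from $a$ by an equicontinuous family of linear maps of $\mathcal S$. Indeed, after rescaling, the nonlinear part of the coordinate change contributes a real phase of size $O(|z|^2)$, whose derivatives are polynomially bounded uniformly in $\lambda$. These maps do not involve $N$. The case already proved, with a larger $A$, gives (b). ∎

### 4.3. Gaussian beams

We use the standard construction [R, KKL]. Given a pair $c$, a unit speed geodesic $\gamma:\bar I\to X$ and $\sigma\ge1$, there is $U=e^{i\sigma\varphi}\mathsf a$ with the following properties.

- $(\partial_t^2+P_c)U=O(\sigma^{-\infty})$ in $C^\infty(\bar I\times X)$.
- At $(t,\gamma(t))$ we have $\varphi=0$, $\partial_t\varphi=-1$ and $d_y\varphi=\dot\gamma(t)^\flat$.
- $\operatorname{Im}\varphi(t,y)\ge C^{-1}d(y,\gamma(t))^2$ on $\operatorname{supp}\mathsf a$.
- $\mathsf a=\mathsf a_0+O(\sigma^{-1})$ in $C^\infty$. At $(0,\gamma(0))$ we normalize $\mathsf a_0=1$ and $\nabla_y^2\varphi=ig$.

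All bounds are uniform in $\gamma$ and for $c$ in a $C^\infty$-compact set. Call the 2-jet of $\varphi$ and the value of $\mathsf a_0$ along $\gamma$ the *leading data*. They solve ordinary differential equations and depend continuously on $(g,\gamma)$.

Suppose $\sigma$ is comparable to $\lambda$. In a chart, $U$ and its first derivatives divided by $\lambda$ have the form
$$e^{i\sigma\dot\gamma(t)^\flat\cdot(y-\gamma(t))}\,a_t\big(\sqrt\lambda\,(y-\gamma(t))\big).\tag{14}$$
By Taylor's formula, $a_t$ differs by $O(\lambda^{-1/2})$ in $\mathcal S$ from a Gaussian determined by the leading data and $\sigma/\lambda$. A fixed cutoff equal to 1 near $\gamma(t)$ changes (14) by $O(\lambda^{-\infty})$. We insert such cutoffs without comment.

## 5. The linear estimate

**Proposition 7.** For each $s$ there are $r$, $C$ and a $C^\infty$ neighbourhood $\mathcal U$ of $c_0$ with the following property. If $c\in\mathcal U$, and $\mathbf h\in L^2(X)$ is real and supported in $M$, then its solenoidal part in (5) satisfies
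$$\|\mathbf k\|_{H^{-r}(X)}\le C\|\mathcal A_c\mathbf h\|_s .$$

**Proof.** Put $|\mathbf k|_N=\max(|k|_N,|\varrho|_{N+2})$. By Lemma 6(a), it suffices to prove $|\mathbf k|_N\le C\|\mathcal A_c\mathbf h\|_s$ near $c_0$ for one value of $N$.

Fix $N\ge2s+n+2$ and suppose this estimate fails. Then there are $c_j\to c_0$ in $C^\infty$ and real $\mathbf h_j=\mathbf k_j+D_{c_j}Y_j$, supported in $M$, with
$$|\mathbf k_j|_N=1,\qquad\|\mathcal A_{c_j}\mathbf h_j\|_s\to0 .$$
We show that this is impossible for large $N$.

In the rest of the proof, **constants $C$ are independent of $N$ and of the sequence**. The symbols $O(\cdot)$ and $o(1)$ refer to $j\to\infty$ and may depend on both. We pass to subsequences freely.

*Step 1: the weak limit is zero.* Put $r=N+n+3$. The sequence $\mathbf k_j$ is bounded in $H^{-r}$. On $O$ we have $\mathcal L_{Y_j}g_j=-k_j$. By (4), there are fields $\tilde Y_j$, bounded in $H^{1-r}(X)$, that agree with $Y_j$ on $O$. Set
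$$\mathbf h_j'=\mathbf k_j+D_{c_j}\tilde Y_j .$$
This is supported in $M$, and $\mathcal A_{c_j}\mathbf h_j'=\mathcal A_{c_j}\mathbf h_j$ by (3).

Take weak limits, obtaining $\mathbf h'=\mathbf k+D_{c_0}\tilde Y$. For fixed sources the waves converge in $C^\infty$, so $\mathcal A_{c_0}\mathbf h'=0$. By Theorem 4, $\mathbf k=D_{c_0}Y$ for some distributional field $Y$. Since $\operatorname{div}_{g_0}k=0$, ellipticity and the absence of Killing fields give $Y=0$. Thus $\mathbf k_j\to0$ weakly in $H^{-r}$, and strongly in $H^{-r-1}$.

*Step 2: rescaling at a near-maximum.* Choose a chart $U_\alpha$, a component, and points $(x_j,\xi_j)$ at which the quotient defining $|\mathbf k_j|_N$ is at least $1/2$. By Step 1, $\lambda_j=\langle\xi_j\rangle\to\infty$. By the rapid decay of $b$, the distance from $x_j$ to $\operatorname{supp}\chi_\alpha$ tends to 0. We may assume
$$x_j\to x_*,\qquad\xi_j/\lambda_j\to\xi_*,\qquad|\xi_*|=1 .$$
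Let $e$ be the $g_0$-unit vector at $x_*$ in the direction dual to $\xi_*$. Since $\mathbf k_j$ and $b$ are real, we may replace $\xi_j$ by $-\xi_j$. We may therefore assume that Lemma 5 applies to $e$ itself, with some time $\ell$.

Put $W_j=W(x_j,\xi_j)$ and define
$$H_j(a)=W_j^{-N}(\tilde\chi_\alpha k_j)([a]_{x_j,\xi_j,\lambda_j}),\qquad R_j(a)=W_j^{-N-2}(\tilde\chi_\alpha\varrho_j)([a]_{x_j,\xi_j,\lambda_j}).$$
By Lemma 6(b), these are equicontinuous families of tempered distributions. They converge along a subsequence to a matrix-valued distribution $H$ and a scalar distribution $R$. By equicontinuity, we may also pass to the limit along profiles $a_j\to a$ in $\mathcal S$. Writing $|\cdot|$ for the largest component, we get
$$|(H,R)(a)|\le p(a),\qquad|(H,R)(b)|\ge\tfrac12,\tag{15}$$
with $p$ independent of $N$.

Test the equation $\operatorname{div}_{g_j}k_j=0$ against $\lambda_j^{-1}W_j^{-N}[a]_{x_j,\xi_j,\lambda_j}$, cut off near $x_*$. Only the derivative of the exponential survives in the limit. Hence
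$$e^iH_{il}=0.\tag{16}$$

*Step 3: two beams.* Fix $\zeta\in\mathbb R^n$ and a vector $w\perp e$ at $x_*$ with $|w|\le\epsilon/4$. Constants $C$ will also be independent of $\zeta$ and $w$.

Put $\xi_j'=\xi_j+\sqrt{\lambda_j}\,\zeta$. Using the metric $g_j(x_j)$, let $e_j$ be the unit vector in the direction dual to $\xi_j'$, and let $w_j$ be the projection of $w$ onto $e_j^\perp$. Define
$$\omega_{1j}=w_j+\sqrt{1-|w_j|^2}\,e_j,\qquad\omega_{2j}=w_j-\sqrt{1-|w_j|^2}\,e_j,\qquad\sigma_j=\frac{|\xi_j'|_{g_j}}{2\sqrt{1-|w_j|^2}} .$$
Then
$$\sigma_j(\omega_{1j}-\omega_{2j})^\flat=\xi_j',\qquad\frac{\sigma_j}{\lambda_j}\to\sigma_*=\frac{|\xi_*|_{g_0}}{2\sqrt{1-|w|^2}}.\tag{17}$$
Let $\gamma_{ij}$ be the $g_j$-geodesic with initial data $(x_j,\omega_{ij})$, and let $U_{ij}$ be its beam with parameter $\sigma_j$. These geodesics converge to $g_0$-geodesics $\gamma_1,\gamma_2$, with initial velocities $\omega_1,\omega_2$, to which Lemma 5 applies.

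Choose a smooth $\beta(t)$ equal to 0 for $t\le-\ell-\epsilon$ and to 1 for $t\ge-\ell$. Choose $\eta_1\in C_c^\infty(O)$ equal to 1 near the two arcs in Lemma 5(a). Use the sources
$$f_j=\eta_1[\partial_t^2,\beta(t)]U_{1j},\qquad f_j'=\eta_1[\partial_t^2,\beta(-t)]\overline{U_{2j}} .$$
Their $H^s$ norms are $O(\lambda_j^{s+1})$. By energy estimates, the corresponding waves satisfy
$$u_j=\beta(t)U_{1j}+O(\lambda_j^{-\infty}),\qquad v_j=\beta(-t)\overline{U_{2j}}+O(\lambda_j^{-\infty})$$
in $C^\infty(\bar I\times X)$.

By Lemma 5(b), $f_j\,dv_j+f_j'\,du_j=O(\lambda_j^{-\infty})$ in $C^\infty$. So (3) and the boundedness of $\tilde Y_j$ give
$$\mathcal A_{c_j}\mathbf k_j(f_j,f_j')=\mathcal A_{c_j}\mathbf h_j(f_j,f_j')+O(\lambda_j^{-\infty})=O(\lambda_j^{2s+2}).$$
Since $N\ge2s+n+2$, it follows that
$$\int_I\mathcal E_j(t)\,dt\to0,\qquad\text{where }\ \mathcal E_j(t)=W_j^{-N}\lambda_j^{(n-3)/2}\big\langle\mathbf k_j,E(u_j,v_j)(t)\big\rangle.\tag{18}$$

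Only arbitrarily small fixed neighbourhoods of the meeting times of $\gamma_1,\gamma_2$ in $(-\ell,\ell)$ contribute to this limit. Both time cutoffs equal 1 there. There are at most $C$ such times. At each of them the relative speed is at least $C^{-1}$, because $|\omega_1-\omega_2|\ge1$ and the geodesic flow is uniformly bi-Lipschitz for $|t|\le\tau$.

*Step 4: nonzero meeting times.* Let $t_0\ne0$ be a meeting time. Work in a chart whose cutoff $\tilde\chi$ equals 1 near the meeting point. For $t$ near $t_0$, put
$$d_j(t)=\gamma_{1j}(t)-\gamma_{2j}(t),\qquad\Xi_j(t)=\sigma_j\big(\dot\gamma_{1j}(t)^\flat-\dot\gamma_{2j}(t)^\flat\big).$$
Let $\kappa_1=(1+\kappa)/2<1$. By Lemma 5(c) and (17), on a small interval $I_0$ about $t_0$ and for large $j$,
$$|\Xi_j(t)|\ge\lambda_j/C,\qquad W\big(\gamma_{1j}(t),\Xi_j(t)\big)\le\kappa_1W_j.\tag{19}$$

Multiply the tensor component of $E(u_j,v_j)(t)$ by $\lambda_j^{n/2-2}$, and the scalar component by $\lambda_j^{n/2}$. By (14), up to negligible errors, the results are packets of scale $\lambda_j$ centred at $(\gamma_{1j}(t),\Xi_j(t))$. Their profiles are finite sums of products
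$$a_{1,t}(z)\,\overline{a_{2,t}}\big(z+\sqrt{\lambda_j}\,d_j(t)\big),$$
multiplied by unimodular constants and rescaled smooth coefficients.

Any Schwartz seminorm of such a product is at most $(1+\sqrt{\lambda_j}\,|d_j(t)|)^{-2}$ times a product of seminorms of the two factors. As $j\to\infty$, the factors approach a compact family of Gaussians determined by $g_0$ and the atlas. So the limit superior of each fixed seminorm of the factors is bounded independently of $N$ and of the sequence. Lemma 6(b), (19) and $W_j\le C\lambda_j$ now give
$$|\mathcal E_j(t)|\le(C+o(1))\,\kappa_1^N\,\frac{\sqrt{\lambda_j}}{(1+\sqrt{\lambda_j}\,|d_j(t)|)^2}+O(\lambda_j^{-\infty}).$$
If $I_0$ is small, one component of $d_j$ has derivative of modulus at least $C^{-1}$ throughout $I_0$. Integrating,
$$\limsup_{j\to\infty}\int_{I_0}|\mathcal E_j(t)|\,dt\le C\kappa_1^N.\tag{20}$$

*Step 5: the meeting at time zero.* Let $\Psi_j=\varphi_{1j}-\overline{\varphi_{2j}}$. At $(0,x_j)$ we have $\Psi_j=0$, $\partial_t\Psi_j=0$ and $\sigma_jd_y\Psi_j=\xi_j'$. Substitute $t=t'/\sqrt{\lambda_j}$ and $y=x_j+z/\sqrt{\lambda_j}$. Then, locally in $C^\infty$,
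$$\sigma_j\Psi_j-\xi_j\cdot(y-x_j)\longrightarrow\zeta\cdot z+Q(t',z).$$
Here $Q$ is a complex quadratic form determined by the limiting leading data and $\sigma_*$. In particular it does not depend on $\zeta$. Its coefficients are bounded by $C$, and
$$\operatorname{Im}Q\ge C^{-1}\big(|z-t'\omega_1|^2+|z-t'\omega_2|^2\big)\ge C^{-1}(t'^2+|z|^2).$$
For $t$ near 0, the last bound also holds for $\sigma_j\operatorname{Im}\Psi_j$ on the support of the product of the amplitudes. The derivatives of the rescaled phase grow at most polynomially, uniformly in $j$. Dominated convergence therefore applies in every Schwartz seminorm. Put
$$G(z)=\int_{\mathbb R}e^{iQ(t',z)}\,dt' .$$

At $(0,x_j)$, the tensor component of $\lambda_j^{-2}E(u_j,v_j)$, with indices raised, tends to
$$-\sigma_*^2\Big(\omega_1\odot\omega_2+\tfrac12\big(1-\langle\omega_1,\omega_2\rangle\big)g_0^{-1}\Big)=-\sigma_*^2\Big(w\otimes w+(1-|w|^2)(g_0^{-1}-e\otimes e)\Big).$$
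The scalar component of $E(u_j,v_j)$ tends to 1 there, and $(W_j/\lambda_j)^2\to4\sigma_*^2(1-|w|^2)$. By (16), the contribution of a small interval about 0 to (18) therefore tends to
$$-\sigma_*^2\sqrt{\det g_0(x_*)}\ S_w(e^{i\zeta\cdot z}G),\qquad S_w:=H_{il}w^iw^l+(1-|w|^2)(\operatorname{tr}_{g_0}H-4R).$$
Combining this with (18) and (20), we obtain
$$|S_w(e^{i\zeta\cdot z}G)|\le C\kappa_1^N\qquad\text{for all }\zeta\in\mathbb R^n.\tag{21}$$

*Step 6: conclusion.* The function $G$ is a nonzero constant times the exponential of a quadratic form. This constant, its reciprocal and the coefficients of the form are bounded by $C$. For $a\in C_c^\infty(\mathbb R^n)$, Fourier inversion gives
$$a=(2\pi)^{-n}\int\widehat{(a/G)}(\zeta)\,e^{i\zeta\cdot z}G\,d\zeta,$$
with convergence in $\mathcal S$. So (21) yields $|S_w(a)|\le C_a\kappa_1^N$, with $C_a$ independent of $N$ and $w$.

Now $S_w-(1-|w|^2)S_0=H_{il}w^iw^l$. Polarization on $e^\perp$, together with (16), bounds $H(a)$. The bound on $S_0(a)$ then bounds $R(a)$. Thus
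$$|(H,R)(a)|\le C_a\kappa_1^N .$$
Choose $a\in C_c^\infty$ with $p(a-b)\le1/4$. This choice is independent of $N$. By (15), $1/4\le C_a\kappa_1^N$, which is false for large $N$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

It suffices to treat $\mu>1/2$. Indeed, the left side of (1) will be at most 1, and then the estimate for one exponent implies it for all smaller ones. Take $r$ and $\mathcal U$ from Proposition 7, and put
$$\theta=\frac1{4r+1},\qquad\vartheta=\theta\Big(\frac1\mu-1\Big).$$
By interpolation and Sobolev embedding, there is an integer $l>m$ such that
$$\|\mathbf h\|_{C^m(M)}^{1+\vartheta}\le C\|\mathbf h\|_{L^2(M)}\quad\text{whenever }\|\mathbf h\|_{C^l(M)}\le1.\tag{22}$$
Extend $c_i-c_0$ to $X$ by a linear extension operator that is bounded in every $C^K$. If $K$ is large and $\varepsilon_0$ is small, then $c_1\in\mathcal U$, and both (6) and the case $r=0$ of (4) hold uniformly for $c_1$.

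*Step 1: the gauge.* We use the solenoidal gauge of [CDS]. For a field $Y\in C^{l+1,1/2}(M)$ vanishing on $\partial M$, put $\psi_Y(x)=\exp^{g_0}_xY(x)$. The map
$$(g_1,g_2,Y)\mapsto\operatorname{div}_{g_1}(\psi_Y^*g_2)\in C^{l-1,1/2}(M)$$
is $C^1$ when the metrics vary in $C^{l+3}(X)$. Its derivative in $Y$ at $(g_0,g_0,0)$ is $Y\mapsto\operatorname{div}_{g_0}\mathcal L_Yg_0$ with Dirichlet conditions. This is an isomorphism, by Korn's inequality and Schauder theory.

The implicit function theorem gives a small zero $Y$, with $Y=0$ if $g_1=g_2$. It is smooth up to the boundary by elliptic regularity. Hence $\psi=\psi_Y\in\mathrm{Diff}_\partial$.

Replace $c_2$ on $M$ by $\psi^*c_2$, which does not change the data. Put $\mathbf h=(h,\rho)=c_2-c_1$ on $M$, and extend it by zero to $X$. Then $\operatorname{div}_{g_1}h=0$ in the interior of $M$. By decreasing $\varepsilon_0$, we can make $\|\mathbf h\|_{C^l(M)}$ as small as we wish.

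*Step 2: the linearization error.* We claim that
$$\|\mathcal A_{c_1}\mathbf h\|_s\le C\big(\delta_s(c_1,c_2)+\|\mathbf h\|_{C^1(M)}^2\big).\tag{23}$$
Let $f,f'$ have $H^s$ norm at most 1, and let $u,v$ be their waves on $X$ for $c_1$. These are bounded in $H^{s+1}$ on bounded time intervals. Multiply their traces on $\partial M$ by a cutoff in $C_c^\infty(-T/2,T/2)$ that equals 1 on $I$. This gives boundary data $\phi,\phi'$ that are bounded in $H^s$.

Let $u_i$ be the forward solution in $M$ for $c_i$ with boundary value $\phi$. Let $v_i$ be the backward solution with boundary value $\phi'$. Then $u_1=u$ and $v_1=v$ on $I\times M$. Write $J_i$ for $J_{c_i}$ with integration restricted to $I\times M$. Green's formula gives
$$\langle\Lambda_{c_i}\phi,\phi'\rangle=J_i(u_i,v_2),\qquad J_2(u_2-u_1,v_2)=0.$$
Therefore
$$\langle(\Lambda_{c_2}-\Lambda_{c_1})\phi,\phi'\rangle=(J_2-J_1)(u_1,v_2).$$
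The difference $v_2-v_1$ has zero boundary and final data. It solves the $c_2$ wave equation with source $(P_{c_1}-P_{c_2})v_1$. So $\|v_2-v_1\|_{H^1(I\times M)}\le C\|\mathbf h\|_{C^1}$. Taylor expansion of the coefficients of $J$ now gives
$$(J_2-J_1)(u_1,v_2)=\mathcal A_{c_1}\mathbf h(f,f')+O(\|\mathbf h\|_{C^1}^2),$$
which proves (23).

*Step 3: recovering $\mathbf h$ from $\mathbf k$.* Decompose $\mathbf h=\mathbf k+D_{c_1}Y$ as in (5). We argue as in [SU2]. On $O$ we have $\mathcal L_Yg_1=-k$, so (4) gives $\|Y\|_{H^1(O)}\le C\|k\|_{L^2}$. Choose $Y'\in H^1(M)$ with the same boundary trace as $Y$ and with $\|Y'\|_{H^1(M)}\le C\|k\|_{L^2}$.

Since $h$ is divergence free in $M$, it is orthogonal there to $\mathcal L_{Y-Y'}g_1$. Hence
$$\|h\|_{L^2(M)}^2=\langle h,\,k+\mathcal L_{Y'}g_1\rangle_{L^2(M)}\le C\|h\|_{L^2(M)}\|k\|_{L^2(X)} .$$
Together with $\rho=\varrho+Yq_1$ and (6), this gives
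$$\|\mathbf h\|_{L^2(M)}\le C\|\mathbf k\|_{L^2(X)}.\tag{24}$$

*Step 4: absorbing the error.* This step follows the scheme of [SU3]. Put $\mathsf x=\|\mathbf h\|_{C^m(M)}$ and $\delta=\delta_s(c_1,c_2)$. Extension by zero is bounded in $H^{1/4}$, so (6) gives $\|\mathbf k\|_{H^{1/4}}\le C\mathsf x$. By (22), (24), interpolation, Proposition 7 and (23),
$$\mathsf x^{1+\vartheta}\le C\|\mathbf k\|_{H^{-r}}^\theta\|\mathbf k\|_{H^{1/4}}^{1-\theta}\le C(\delta+\mathsf x^2)^\theta\,\mathsf x^{1-\theta}.$$
Thus $\mathsf x^{1/\mu}\le C(\delta+\mathsf x^2)$. Since $1/\mu<2$, the last term can be absorbed when $\varepsilon_0$ is small. This proves (1). ∎

### Proof of Theorem 2

We use the boundary control uniqueness theorem [BK; KKL, Chapter 4]. It states that two pairs with equal data differ by an element of $\mathrm{Diff}_\partial$, provided $T>2\max_xd(x,\partial M)$ for both metrics. The factor $dS_g$ in our data is harmless, since the principal symbol of $\Lambda_c$ at normal incidence determines it. The time condition holds on $\mathcal K$, because $2d(x,\partial M)\le L(g)$.

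Suppose Theorem 2 fails. Then there are $c_j,c_j'\in\mathcal K$ with
$$\|\psi^*c_j'-c_j\|_{C^m}>j\,\delta_s(c_j,c_j')^\mu\qquad\text{for all }\psi\in\mathrm{Diff}_\partial .$$
Taking $\psi=\mathrm{id}$ shows that $\delta_s(c_j,c_j')\to0$. Along a subsequence, $c_j\to c$ and $c_j'\to c'$ in $C^\infty$, and then $\Lambda_c=\Lambda_{c'}$. So $c=\Psi^*c'$ for some $\Psi\in\mathrm{Diff}_\partial$. Both $c_j$ and $\Psi^*c_j'$ converge to $c$, and Theorem 1 at $c$ gives a contradiction. ∎

### Proof of Corollary 3

Use the pair $c_0=(g,0)$, with the potential extended by zero. Suppose that $0\ne F\in L^\infty(\Omega)$ annihilates all the products. We may assume that $F$ is real, and we extend it by zero. Let
$$\rho(x)=\int x_0^d\,F(x_0,x)\,dx_0$$
be its first moment that is not identically zero.

For $z>0$, put $\mathsf R(z)=(z^2-\Delta_g)^{-1}$ on $X$. If $a,a'\in C_c^\infty(O)$, then $e^{izx_0}\mathsf R(z)a$ and $e^{-iz'x_0}\mathsf R(z')a'$ are harmonic on $\mathbb R\times M$. Pair their product with $F$, divide by $(z-z')^d$ and let $z'\to z$. This gives
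$$\langle\rho\,\mathsf R(z)a,\mathsf R(z)a'\rangle=0\qquad(z>0).$$
The left side is the Laplace transform of
$$\mathcal G(t)=\int_0^t\langle\rho\,\mathsf S(t')a,\mathsf S(t-t')a'\rangle\,dt',\qquad\mathsf S(t)=\frac{\sin(t\sqrt{-\Delta_g})}{\sqrt{-\Delta_g}} .$$
So $\mathcal G=0$. For product sources $f=\alpha(t)a(x)$ and $f'=\alpha'(t)a'(x)$, Duhamel's formula gives
$$\mathcal A_{c_0}(0,\rho)(f,f')=\iint_{t_1<t_2}\alpha(t_1)\alpha'(t_2)\,\mathcal G(t_2-t_1)\,dt_1\,dt_2=0 .$$
By density, $\mathcal A_{c_0}(0,\rho)=0$. Since the potential is zero, Theorem 4 gives $(0,\rho)=(\mathcal L_Zg,0)$. Hence $\rho=0$, a contradiction. ∎
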